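\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{THM}{Main result}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\O{\mathcal{O}}
\def\NA{\mathcal{N}}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\dd{\lvert\boldsymbol{d}\rvert}
\let\leq\leqslant \let\geq\geqslant
\DeclareMathOperator{\codim}{codim}

\title{Complete intersections whose cotangent bundles are not ample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ample cotangent bundle, complete intersection, Noether--Lefschetz locus, log canonical centre}
\subjclass{14M10}

\begin{document}
\begin{abstract}
We determine the codimension of the locus where Debarre's ampleness property fails for complete intersections of large degree in projective space, and its leading term in other ambient varieties.
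\end{abstract}
\maketitle

Debarre~\cite{Deb05} conjectured that a general complete intersection of large degree has ample cotangent bundle as soon as its codimension is at least its dimension. This was proved by Brotbek and Darondeau~\cite{BD18} and by Xie~\cite{Xie18}. The word ``general'' cannot be removed, since a smooth complete intersection may contain a line. We show that containing a line is the most frequent way for ampleness to fail.

\begin{THM}
Let $c\geq n\geq2$, $N=n+c$ and $d\geq N^{18}$. Among the smooth complete intersections of $c$ hypersurfaces of degree $d$ in $\P^N_\C$, those whose cotangent bundle is not ample form a subset of codimension exactly
\[
c(d+1)-2(N-1).
\]
It has a single component of this codimension, made of the complete intersections that contain a line.
\end{THM}

For example, for surfaces cut out by two equations of large degree $d$ in $\P^4$, the theorems just quoted say that the exceptions have codimension at least $1$. Their codimension is $2d-4$.

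We also treat unequal degrees and arbitrary ambient varieties. Let $M\subset\P^r$ be a smooth complex projective variety of dimension $N=n+c$, with $c\geq n\geq2$. Fix degrees $d_1\leq\dots\leq d_c$, with sum $\dd$, and put
\[
R=\C[x_0,\dots,x_r],\qquad S=R_{d_1}\oplus\dots\oplus R_{d_c}.
\]
An element $s\in S$ cuts out a subscheme $X_s\subset M$. Let $S^\circ\subset S$ be the open set where $X_s$ is smooth of dimension $n$. Our object of study is the closed subset
\[
\NA=\{s\in S^\circ\mid \Omega_{X_s}\text{ is not ample}\}.
\]
We give the empty set infinite codimension. For large degrees, using the complete linear systems $|\O_M(d_i)|$ instead of $S$ does not change $\codim\NA$.

\begin{theo}\label{thm:PN}
Let $M=\P^N$. Assume that $d_1\geq2$ and that
\[
d_c\leq\big(d_{c-j}/N^{12}\big)^{2j+1}\qquad(1\leq j\leq n-1).
\]
The complete intersections containing a line form a component of $\NA$, of codimension $\sum(d_i+1)-(2N-2)$. Those containing a smooth conic are dense in a second component, of codimension $\sum(2d_i+1)-(3N-1)$. Every other component has codimension greater than $\sum(2d_i+1)$.
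\end{theo}

The main result is the case of equal degrees. In a variety without lines, other curves, possibly non-reduced, take over their role. Call a one-dimensional closed subscheme $\Gamma\subset M$ \emph{admissible} if its Zariski tangent spaces have dimension at most $n$ everywhere, and less than $n$ outside a finite set. Set
\[
\ell_n(M)=\inf\{\deg\Gamma\mid\Gamma\text{ is admissible and }\O_{\P(\Omega_\Gamma)}(1)\text{ is not ample}\}.
\]
Thus $\ell_n(M)=1$ if $M$ contains a line, and $\ell_n(M)=\infty$ if $\Omega_M$ is ample.

\begin{theo}\label{thm:M}
There is a constant $K$, depending only on $M\subset\P^r$, with the following properties.
\begin{enumerate}
\item If $d_{c-n+1}>K$, then $\displaystyle\codim\NA\geq\min_{0\leq j\leq n-1}(d_{c-j}/K)^{2j+1}$.
\item If $\ell_n(M)<\infty$, if $d_1\geq K$, and if $d_c\leq(d_{c-j}/K)^{2j+1}$ for $1\leq j\leq n-1$, then
\[
\big|\codim\NA-\ell_n(M)\,\dd\big|\leq K.
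\]
\end{enumerate}
\end{theo}

The theorem of~\cite{BD18} concerns the large multiples of a fixed multi-degree. All our hypotheses on the degrees hold for such multiples.

These statements have two limitations. First, the powers of $N$ are surely far from optimal. Second, when $d_c$ is very much larger than the other degrees, we only obtain the lower bound~(1). Some restriction of this kind is needed: the formula of Theorem~\ref{thm:PN} can fail without it, and the exponent $2j+1$ is optimal whenever $2j+1<n$ (Sect.~\ref{sse:condition}). We do not know the optimal exponents for larger $j$.

\medskip
Earlier refinements of Debarre's conjecture concern the general complete intersection. Deng~\cite{Den20} improved Xie's bound on the degrees. Brotbek~\cite{Bro14} gave small bounds for surfaces, and Coskun and Riedl~\cite{CR20} gave polynomial bounds in large codimension. Etesse~\cite{Ete21} extended the theorem to Schur powers of the cotangent bundle. We are not aware of a previous determination of $\codim\NA$. Our proof does not use these results.

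The model for Theorem~\ref{thm:PN} is the description by Green~\cite{Gre88,Gre89} and Voisin~\cite{Voi88,Voi89} of the largest components of the Noether--Lefschetz locus, where lines and conics also come first. Theorem~\ref{thm:strong} below is similarly a counterpart of the results of Otwinowska~\cite{Otw03} on components of small codimension. From this circle of ideas we take the use of Macaulay's estimates on the tangent space of a component.

Three other ideas are borrowed. The bigness of the cotangent bundle is obtained from Morse inequalities, as in~\cite{Bro14}. Canonical classes of subvarieties are bounded from below by means of twisted vector fields on the total space of a family, following Clemens, Ein and Voisin~\cite{Cle86,Ein88,Voi96}. They are bounded from above by cutting down log canonical centres, as in the work of Angehrn and Siu~\cite{AS95}, and applying Kawamata's subadjunction~\cite{Kaw98}; Takayama~\cite{Tak08} has studied base loci in this way. The work here consists in producing vector fields along an arbitrary subvariety of $S$, and in playing the two bounds against each other.

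\section{Outline of the proof of Theorem~\ref{thm:PN}}

In this section $M=\P^N$, all the degrees equal $d$, and constants depending on $N$ are ignored. Let $\Sigma$ be a component of $\NA$, of codimension $k$, and let $X$ be a very general member of $\Sigma$. Write $\pi\colon P=\P(\Omega_X)\to X$, and take $t=\varepsilon d$ with $\varepsilon$ small.

\subsection{Vector fields along a special family}
On the universal family over $S^\circ$, vector fields with poles of bounded order span the tangent spaces. They need not be tangent to $\Sigma$. We correct them after multiplying by $g^2$, where $g$ is a form of degree $t$. The point is that this imposes only $O(k)$ linear conditions on $g$. The corrected fields therefore span what we need outside a set $B$ that imposes $O(k)$ conditions on forms of degree $t$. Consequently, if $Z\subset P$ does not lie above $B$, then $K_Z$ is at least $K_P|_Z$, up to an error of size $t$.

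\subsection{Cutting down to a negative curve}
Suppose that a curve $C\subset P$ violates ampleness and does not lie above $B$. There is a class $A$ that has degree about $-d\deg C$ on $C$ and is big on $\pi^{-1}(Y)$ for every subvariety $Y\subset X$. Using $A$, we produce smaller and smaller log canonical centres $Z\supset C$, with $K_Z\leq(K_P+\lambda A)|_Z$. While $\lambda\leq1$, the centre is a union of fibres of $\pi$, so $A$ is big on it and we can continue. Once $\lambda>1$, the lower bound on $K_Z$ itself provides a class that is big on $Z$ and negative on $C$, so again we can continue. The dimension would decrease forever, which is absurd.

\subsection{Counting conditions}
All the offending curves thus lie above $B$. When $k=O(d)$, the set $B$ has dimension at most one and its curves have bounded degree. An elementary count then shows that lines, followed by conics, impose the fewest conditions. For unequal degrees, the argument is run $n$ times with increasing values of $t$.

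\section{Ampleness of the cotangent bundle in families of small codimension}

Curves are reduced and irreducible. We write $\P(\cdot)$ for the space of rank one quotients, and omit pullbacks of divisor classes from the notation. For a closed subset or subscheme $B\subset\P^r$, we let $h_B(t)$ be the codimension in $R_t$ of the space of forms vanishing on $B$. The facts about $h_B$ that we need are gathered in Sect.~\ref{se:hilbert}. Note that $r\geq N\geq2n\geq4$.

On the flag variety $\P(\Omega_{\P^r})$, let $H$ be the hyperplane class, $\xi$ the tautological class, and $\eta=\xi+2H$. Then $\eta$ is the pullback of the Pl\"ucker class of the Grassmannian of lines. Both $\eta$ and $H$ are globally generated, and their combinations with positive coefficients are ample. Once $s\in S^\circ$ is fixed, we write $X=X_s$ and $\pi\colon P=\P(\Omega_X)\to X$.

\subsection{Bigness above subvarieties}

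\begin{lemm}\label{lemm:big}
Let $s\in S^\circ$ and $1\leq j\leq n$. Assume that $\delta=d_{c-j+1}\geq3$, and put $a=(\delta-2)/(2n^2)$. Then $\eta-aH$ is big on $\pi^{-1}(Y)$ for every irreducible $Y\subset X$ with $1\leq\dim Y\leq j$.
\end{lemm}

\begin{proof}
Let $\Omega'$ be the quotient of $\Omega_M|_X$ by the differentials of the first $c-j$ equations. It is a vector bundle, $\Omega'(2)$ is globally generated, and there is an exact sequence
\[
0\to\bigoplus_{i>c-j}\O_X(2-d_i)\to\Omega'(2)\to\Omega_X(2)\to0.
\]
Define Segre classes by $s(\mathcal E)=1/c(\mathcal E^\vee)$. Then
\[
s(\Omega_X(2))=s(\Omega'(2))\cdot\sum_{i=0}^j e_iH^i,
\]
where $e_i$ is the $i$th elementary symmetric function of the $j$ numbers $d_{c-j+1}-2,\dots,d_c-2$. For $1\leq i\leq j$ one has $ie_i\geq(j-i+1)(\delta-2)e_{i-1}$, hence $e_i\geq2na\,e_{i-1}$.

Put $y=\dim Y$, $p=n-1+y$ and $\sigma_i=H^i\cdot s_{y-i}(\Omega'(2))\cdot Y$. All the $\sigma_i$ are non-negative, and $\sigma_y>0$. On $\pi^{-1}(Y)$, which has dimension $p<2n$, we get
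\[
\eta^p=\sum_{i=0}^ye_i\sigma_i\geq2na\sum_{i=1}^ye_{i-1}\sigma_i=2na\,\eta^{p-1}H>p\,\eta^{p-1}\cdot aH.
\]
Since $\eta$ and $aH$ are nef, this is Siu's criterion for the bigness of their difference \cite[Theorem~2.2.15]{Laz04}.
\end{proof}

\subsection{Construction of vector fields}
For $I\subset\{1,\dots,c\}$, put $S_I=\bigoplus_{i\in I}R_{d_i}$. For $f\in S_I$, let $\nabla f$ be the list of all first partial derivatives of its components. It is an element of degree $0$ of the graded module
\[
Q=\bigoplus_{i\in I}R(d_i-1)^{\oplus(r+1)}.
\]

\begin{lemm}\label{lemm:square}
Let $t\geq1$, and assume that $d_i\geq rt$ for all $i\in I$. Let $V\subset S_I$ be a subspace of codimension at most $k$. There is a subspace $U\subset R_t$, of codimension at most $4rk$, such that
\[
g^2\,\nabla f\in R_{2t}\cdot\nabla V\qquad\text{for all }g\in U,\ f\in S_I.
\]
\end{lemm}

\begin{proof}
We first check that $R_1\cdot\nabla S_I=Q_1$. View $R_p^{\oplus(r+1)}$ as the space of $1$-forms with coefficients of degree $p\geq1$. For $u\in R_{p-1}$ and $v\in R_{p+1}$, the subspace $R_1\cdot\mathrm dR_p$ contains
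\[
x_a\mathrm d(x_bu)-x_b\mathrm d(x_au)=u(x_a\mathrm dx_b-x_b\mathrm dx_a)
\quad\text{and}\quad
\sum_ax_a\mathrm d(\partial_av)=p\,\mathrm dv.
\]
The forms of the first kind span the kernel of the contraction with the Euler field. Those of the second kind span a complement. This proves the claim.

Let $\bar Q=Q/R\cdot\nabla V$, and let $D\subset\bar Q_0$ be the image of $\nabla S_I$. Then $\dim D\leq k$, so $\dim\bar Q_1\leq(r+1)k$. For $i\in I$ one has
\[
\dim R_{d_i-1+t}/\dim R_{d_i}\leq(1+t/d_i)^r<3.
\]
Lemma~\ref{lemm:macaulay} therefore gives $\dim\bar Q_t\leq3(r+1)k\leq4rk$.

For $m\in D$, let $\varphi_m\colon R_t\to\bar Q_t$ be the map $g\mapsto gm$. Choose $m$ so that $\varphi_m$ has maximal rank, and put $U=\ker\varphi_m$. Let $g\in U$ and $m'\in D$. Then $gm'$ lies in the image of $\varphi_m$, for otherwise $\varphi_{m+\varepsilon m'}$ would have larger rank for small $\varepsilon\neq0$. Write $gm'=g'm$. Then $g^2m'=g'gm=0$, as required.
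\end{proof}

The Lie algebra $\mathfrak{gl}_{r+1}$ generates the tangent bundle of $\P(\Omega_{\P^r})$. On $\P(\Omega_M)$, let $\G\subset\mathfrak{gl}_{r+1}\otimes\O$ be the inverse image of $T_{\P(\Omega_M)}$. Fix an integer $\rho\geq0$ such that the vector bundle $\G(\rho\eta+\rho H)$ is globally generated. It depends only on $M\subset\P^r$, and we take $\rho=0$ when $M=\P^N$. For $t\geq1$, define the ample and globally generated class
\begin{equation}\label{eq:E}
E_t=u\,\eta+w_tH,\qquad u=c+(2c+1)\rho,\qquad w_t=2(cr+1)t+(2c+1)\rho.
\end{equation}

\begin{prop}\label{prop:canonical}
Let $\Sigma\subset S^\circ$ be an irreducible closed subset of codimension at most $k$, and let $s\in\Sigma$ be very general. For each $t\geq1$, there is a closed set $B_t\subset\P^r$, cut out by forms of degree $t$, such that $h_{B_t}(t)\leq4rk$ and the following holds.

Let $Z\to P$ be a finite morphism from a normal projective variety, whose image is not contained in $\pi^{-1}(B_t)$. Then $K_Z-K_P+(2n-1)E_t$ is linearly equivalent to an effective Weil divisor.
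\end{prop}

\begin{proof}
A point of $\P(\Omega_{\P^r})$ is a subscheme of length two of $\P^r$. Let $J_i$ be the rank two bundle whose fibre is the space of sections of $\O(d_i)$ on this subscheme. Its determinant is $\eta+(2d_i-2)H$. Put $J=\bigoplus J_i$. Each $f\in S$ defines a section $\hat f$ of $J$.

The zero scheme of $\hat s$ in $\P(\Omega_M)$ is $P$, which is smooth of codimension $2c$. So the derivative $\mathrm d\hat s\colon T_{\P(\Omega_M)}|_P\to J|_P$ is surjective. For a subspace $V\subset S$, define the vector bundle on $P$
\[
\T_V=\{(f,\theta)\in(V\otimes\O_P)\oplus T_{\P(\Omega_M)}|_P\mid\hat f+\mathrm d\hat s(\theta)=0\}.
\]
It contains $T_P$. We may assume that $s$ is a smooth point of $\Sigma$. If $\mathcal P\to\Sigma$ denotes the family of the varieties $\P(\Omega_{X_s})$, then $T_{\mathcal P}|_P=\T_{T_s\Sigma}$.

Put $I=\{i\mid d_i\geq rt\}$ and $V=T_s\Sigma\cap S_I$. Let $U$ be given by Lemma~\ref{lemm:square}, and let $B_t$ be its zero set. Then $h_{B_t}(t)\leq4rk$.

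\smallskip
\emph{Step 1: $\T_{S_I}(E_t-2tH)$ is globally generated.}
Let $\mathcal K$ be the kernel of the evaluation $S_I\otimes\O_P\to J$. The ideal of a length two scheme is generated by the linear forms vanishing on the line it spans, together with the products of two linear forms vanishing at its support. These two families of linear forms make up vector bundles that are globally generated after a twist by $\eta$ and by $H$ respectively. Hence $\mathcal K(\eta+2H)$ is globally generated.

Put $J'=\bigoplus_{i\notin I}J_i$, of rank $q\leq2c$. Let $\G'$ be the kernel of the surjection $\G|_P\to J'$ induced by $\mathrm d\hat s$. It is a quotient of $\bigwedge^{q+1}\G\otimes(\det J')^{-1}$. Since $d_i<rt$ for $i\notin I$, the bundle $\G'(E_t-2tH)$ is globally generated.

An element $\theta\in\mathfrak{gl}_{r+1}$ acts on $S$ by derivation. By equivariance, $\mathrm d\hat s(\theta)=\widehat{\theta s}$ along $P$. Denoting by $(\theta s)_I$ the component in $S_I$, we obtain a map
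\[
\G'\to\T_{S_I},\qquad\theta\mapsto(-(\theta s)_I,\theta).
\]
Its image and $\mathcal K$ span $\T_{S_I}$, which proves the assertion.

\smallskip
\emph{Step 2: $\T_V(E_t)$ is generated by its global sections outside $\pi^{-1}(B_t)$.}
Let $g\in U$. For $f\in S_I$, we can write $g^2\nabla f=\sum g_l\nabla f_l$ with $g_l\in R_{2t}$ and $f_l\in V$. By Euler's formula, the $1$-jet of a form at a point depends linearly on its gradient there. Hence $g^2\hat f=\sum g_l\hat f_l$.

Make such a choice for each $f$ in a basis of a complement of $V$. This gives a map $\Pi\colon S_I\otimes\O_P\to V\otimes\O_P(2tH)$, equal to multiplication by $g^2$ on $V$, such that $(f,\theta)\mapsto(\Pi f,g^2\theta)$ sends $\T_{S_I}$ to $\T_V(2tH)$. On $\T_V$, the latter map is multiplication by $g^2$. It is therefore surjective wherever $g\neq0$, and Step~1 applies.

\smallskip
\emph{Step 3: canonical forms.}
Consider the part of the relative Hilbert scheme of $\mathcal P\to\Sigma$ that parametrizes integral subschemes. By generic smoothness and Noetherian induction, it is a countable union of smooth strata with two properties: over each stratum the universal family has a simultaneous resolution, and each stratum is either smooth over $\Sigma$ or not dominant. We take $s$ outside the images of the non-dominant strata.

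Let $\bar Z\subset P$ be the image of $Z$, and let $e\leq2n-1$ be its codimension. By the choice of $s$, there is a smooth proper family $\mathcal Z$ over an analytic neighbourhood of $s$ in $\Sigma$, with a map to $\mathcal P$ over $\Sigma$, whose fibre at $s$ is a resolution $\tilde Z\to\bar Z$. On $\tilde Z$, the bundles $T_{\mathcal Z}$ and $T_{\mathcal P}$ have determinants $-K_{\tilde Z}$ and $-K_P$. Wedging with the image of $\det T_{\mathcal Z}$ thus gives a map
\[
\textstyle\bigwedge^eT_{\mathcal P}|_{\tilde Z}\to\O_{\tilde Z}(K_{\tilde Z}-K_P).
\]
At a general point of $\tilde Z$, the space $T_P\subset\T_V$ maps onto the $e$-dimensional space $T_{\mathcal P}/T_{\mathcal Z}$. By Step~2, there are $e$ sections of $\T_V(E_t)$ that induce a basis of this quotient. They give a nonzero section of $K_{\tilde Z}-K_P+eE_t$. It pulls back to $Z$, because the dominant rational map $Z\dashrightarrow\tilde Z$ is defined in codimension one. Since $E_t$ is globally generated, we may replace $e$ by $2n-1$.
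\end{proof}

\subsection{Cutting down log canonical centres}
A \emph{pair} $(Z,\Delta)$ consists of a normal projective variety and an effective $\Q$-divisor such that $K_Z+\Delta$ is $\Q$-Cartier. We use subadjunction in the following form.

\begin{theo}[Kawamata~\cite{Kaw98}; see also~\cite{FH23}]\label{thm:sub}
Let $(Z,\Delta)$ be a pair that is log canonical at a point $z$, not necessarily closed. Assume that exactly one log canonical centre passes through $z$, and let $Z'$ be its normalization. For each ample $\Q$-divisor $L$ on $Z$, there is a pair $(Z',\Delta')$, klt at the points above $z$, such that
\[
K_{Z'}+\Delta'\sim_\Q(K_Z+\Delta+L)|_{Z'}.
\]
\end{theo}

The pair is not assumed to be log canonical away from $z$. In this generality, \cite[Theorem~1.1]{FH23} writes $(K_Z+\Delta)|_{Z'}$ as the log canonical class of a generalized pair. This generalized pair has effective boundary, its moduli part is nef on a higher model, and it is generalized klt above $z$. On that model, the sum of the moduli part and $L$ is nef and big. It is thus $\Q$-linearly equivalent to an effective divisor with arbitrarily small singularities, and pushing forward gives $\Delta'$.

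\begin{lemm}\label{lemm:cut}
Let $(Z,\Delta)$ be a pair that is klt at the generic point $z$ of a curve. Let $G$ be an effective $\Q$-Cartier $\Q$-divisor through $z$, let $\lambda$ be its log canonical threshold at $z$, and let $L$ be an ample $\Q$-divisor. There is a subvariety $Z_1\subsetneq Z$ through $z$, with normalization $Z'$, such that:
\begin{enumerate}
\item $Z_1$ is contained in the non-klt locus of $(Z,\Delta+\lambda G)$;
\item $Z_1$ is a component of the non-klt locus of a pair $(Z,\Delta^+)$ for which $\Delta+\lambda G+L-\Delta^+$ is ample;
\item there is a pair $(Z',\Delta')$, klt above $z$, with $K_{Z'}+\Delta'\sim_\Q K_Z+\Delta+\lambda G+L$.
\end{enumerate}
\end{lemm}

\begin{proof}
This is the usual tie-breaking. Let $Z_1$ be minimal among the log canonical centres of $(Z,\Delta+\lambda G)$ through $z$. Let $G'$ be $1/m$ times a general member of $|mL|$ containing $Z_1$, with $m$ large and divisible. Take a log resolution of all these data that carries a log canonical place with centre $Z_1$.

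Consider the divisors $F$ on this resolution whose centre contains $z$ and whose log discrepancy for $\Delta+\lambda G$ is zero. They satisfy $\operatorname{ord}_FG>0$. They satisfy $\operatorname{ord}_FG'>0$ exactly when their centre is $Z_1$. Let $\gamma>0$ be the maximum of $\operatorname{ord}_FG'/\operatorname{ord}_FG$ over these $F$, and put
\[
\Delta^+=\Delta+(\lambda-\varepsilon\gamma)G+\varepsilon G'.
\]
For small rational $\varepsilon>0$, this pair is log canonical at $z$, and $Z_1$ is its only centre through $z$. Moreover $(1-\varepsilon)L+\varepsilon\gamma G$ is ample. This gives (1) and~(2). Theorem~\ref{thm:sub}, applied with this ample divisor, gives~(3).
\end{proof}

\begin{prop}\label{prop:key}
There is a constant $K_0\geq3$, depending only on $M\subset\P^r$ and equal to $N^5$ for $M=\P^N$, with the following property. Keep the notation of Proposition~\ref{prop:canonical}, and let $1\leq j\leq n$ and $t\geq1$ satisfy $d_{c-j+1}\geq K_0t$. Let $W\subset\P^r$ be a closed set cut out by forms of degree $t$, with $\dim(W\cap X)\leq j$. Then $\Omega_X(-1)$ is nef on every curve $Y\subset W\cap X$ that is not contained in $B_t$.
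\end{prop}

\begin{proof}
Let $a=(d_{c-j+1}-2)/(2n^2)$, $A=\eta-aH$ and $E=2nE_t$. In view of~\eqref{eq:E}, we can choose $K_0$ so that the hypothesis implies
\begin{equation}\label{eq:a}
a\geq4+nt+2n(3u+w_t).
\end{equation}
For $M=\P^N$, we have $2n\leq N$ and $c\leq N-2$, so the right-hand side is at most $(2N^3-1)t$. With $K_0=N^5$ we have $a\geq2N^3t-1$, which is enough.

Suppose that the conclusion fails. Then some curve $C\subset P$ above $Y$ satisfies $\xi\cdot C<H\cdot C$, that is, $\eta\cdot C<3H\cdot C$. This curve dominates $Y$. By~\eqref{eq:a},
\begin{equation}\label{eq:negative}
\big(A+(nt+1)H+E\big)\cdot C<0.
\end{equation}
In particular $A\cdot C<0$.

Let $\Theta$ be a $\Q$-divisor class on $P$. By a \emph{centre of class $\Theta$} we mean a pair $(Z,\Delta)$, with a finite morphism $Z\to P$ and a curve $C_Z\subset Z$ mapping onto $C$, such that the pair is klt at the generic point of $C_Z$ and
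\[
K_Z+\Delta\sim_\Q K_P+\Theta.
\]
We consider two types of centres.
\begin{itemize}
\item[(i)] $Z=P\times_XY'$, where $Y'$ is normal, finite over $X$ and of dimension at most $j$, and $\Theta=\lambda A+\mu H$ with $0\leq\lambda\leq1$ and $0\leq\mu\leq nt+1$.
\item[(ii)] $(\Theta+E)\cdot C<0$.
\end{itemize}
We show that a centre of type~(i) exists, and that a centre of either type produces one of smaller dimension, again of one of the two types. This will be a contradiction.

\smallskip
\emph{The first centre.}
If $X\subset W$, then $j=n$, and we take $Z=P$ with $\Delta=0$ and $\Theta=0$. Otherwise, let $G\sim_\Q tH$ be the average of $n+1$ general divisors cut on $X$ by forms of degree $t$ vanishing on $W$. It has multiplicity at least $1$ along $Y$. Its threshold $\lambda_0$ at the generic point of $Y$ is therefore at most $n$. By Bertini's theorem, $(X,\lambda_0G)$ is klt outside $W$.

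Apply Lemma~\ref{lemm:cut} on $X$ with $L=H$. We obtain the normalization $Y'$ of a subvariety of $W\cap X$ containing $Y$, with a boundary $\Delta'$ such that $K_{Y'}+\Delta'\sim_\Q K_X+(\lambda_0t+1)H$. Pulling back by the smooth morphism $\pi$ gives a centre of type~(i).

\smallskip
\emph{How to cut.}
Let $(Z,\Delta)$ be a centre of class $\Theta$. Let $D$ be a class on $P$ that is big on $Z$ and satisfies $D\cdot C<0$. On $Z$, write $D\sim_\Q L+G$ with $L$ ample and $G$ effective. Then $G\cdot C_Z<0$, so $G$ contains $C_Z$. Let $\tau>0$ be its threshold at the generic point of $C_Z$. Lemma~\ref{lemm:cut}, applied with the ample divisor $\tau L$, gives a centre $Z'$ of class $\Theta+\tau D$, with $\dim Z'<\dim Z$.

\smallskip
\emph{Centres of type} (ii).
Since $Y\not\subset B_t$, Proposition~\ref{prop:canonical} applies to $Z$. It shows that
\[
\Theta+E\sim_\Q\big(K_Z-K_P+(2n-1)E_t\big)+\Delta+E_t
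\]
is big on $Z$. Cut with $D=\Theta+E$. The new class $\Theta'$ satisfies $\Theta'+E=(1+\tau)(\Theta+E)$, so the new centre is of type~(ii).

\smallskip
\emph{Centres of type} (i).
By Lemma~\ref{lemm:big}, $A$ is big on $Z$. Cut with $D=A$. The new class is $\Theta'=\lambda'A+\mu H$, where $\lambda'=\lambda+\tau$. If $\lambda'>1$, the new centre is of type~(ii), by~\eqref{eq:negative}.

Assume that $\lambda'\leq1$. Let $p\colon Z\to Y'$ be the projection, which is a $\P^{n-1}$-bundle. Let $\Delta^+$ and $Z_1$ be as in Lemma~\ref{lemm:cut}, and let $\mathcal J$ be the multiplier ideal of $(Z,\Delta^+)$. The class $K_P+\Theta'-(K_Z+\Delta^+)$ is ample, and $K_P+\Theta'$ has degree $\lambda'-n$ on the fibres of $p$. Hence $-i\eta-(K_Z+\Delta^+)$ is $p$-ample for $i\leq n-1$. The relative Nadel vanishing theorem gives
\[
R^ip_*\big(\mathcal J\otimes\O_Z(-i\eta)\big)=0\qquad(1\leq i\leq n-1),
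\]
and the same holds for $i\geq n$ for reasons of dimension.

So $\mathcal J$ is $0$-regular relative to $p$, and $p^*p_*\mathcal J\to\mathcal J$ is surjective \cite[Sect.~1.8]{Laz04}. The non-klt locus of $(Z,\Delta^+)$ is therefore a union of fibres of $p$. Its component $Z_1$ is then the inverse image of a subvariety of $Y'$, and the new centre is of type~(i).
\end{proof}

\subsection{Locating the failure of ampleness}
Both theorems of the introduction are consequences of the next statement.

\begin{theo}\label{thm:strong}
Put $K_1=4r^2K_0$, so that $K_1=4N^7$ for $M=\P^N$. Let $k\geq1$ be an integer such that
\begin{equation}\label{eq:condition}\tag{$\dagger$}
k\leq(d_c/K_1)^2\qquad\text{and}\qquad k\leq(d_{c-j}/K_1)^{2j+1}\quad(1\leq j\leq n-1).
\end{equation}
Let $\Sigma\subset S^\circ$ be an irreducible closed subset of codimension at most $k$, and let $X$ be a very general member of $\Sigma$. Then $\Omega_X(-1)$ is nef on all curves of $X$, with finitely many exceptions, each of degree at most $K_1k/d_c$. If $\Omega_X$ is not ample, then its restriction to one of these curves is not ample.
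\end{theo}

\begin{proof}
Put $m=4rk$ and $t_j=\lfloor d_{c-j+1}/K_0\rfloor$ for $1\leq j\leq n$. Condition~\eqref{eq:condition} implies $d_{c-n+1}\geq K_1$, so $1\leq t_n\leq\dots\leq t_1$.

Let $1\leq j\leq n-1$. We claim that
\begin{equation}\label{eq:dimB}
\dim(B_{t_{j+1}}\cap X)\leq j.
\end{equation}
Since $2j+1<r$, condition~\eqref{eq:condition} gives
\[
\Big(\frac{t_{j+1}+1}{2j+1}\Big)^{2j+1}\geq\Big(\frac{4r\,d_{c-j}}{K_1}\Big)^{2j+1}\geq(4r)^3k>m.
\]
By Lemma~\ref{lemm:hilbert}, $\dim B_{t_{j+1}}\leq2j$. Next, for $0\leq i<j$,
\[
\binom{d_{c-i}+2i+2}{2i+2}\geq\Big(\frac{d_{c-i}}r\Big)^{2i+2}\geq(4rK_0)^2k>k+rm.
\]
By Lemma~\ref{lemm:excess}, a failure of~\eqref{eq:dimB} would place $s$ in a fixed closed subset of $S$ of codimension greater than $k$. A very general point of $\Sigma$ avoids this subset, which proves the claim.

Let $Y\subset X$ be a curve on which $\Omega_X(-1)$ is not nef. Proposition~\ref{prop:key}, with $j=n$ and $W=\P^r$, shows that $Y\subset B_{t_n}$. Suppose that $Y\subset B_{t_{j+1}}$. This set is also cut out by forms of degree $t_j\geq t_{j+1}$. By~\eqref{eq:dimB}, the proposition applies with $W=B_{t_{j+1}}$ and $t=t_j$, and gives $Y\subset B_{t_j}$. By descending induction, $Y\subset B_{t_1}$.

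Now $\binom{t_1+2}2\geq(2r^2d_c/K_1)^2\geq4r^4k>m$. By Lemma~\ref{lemm:hilbert}, $B_{t_1}$ has dimension at most one, and each of its curves has degree at most $2m/(t_1+2)\leq K_1k/d_c$.

Finally, suppose that $\Omega_X$ is ample on each of the finitely many exceptional curves. Then $\xi-\varepsilon H$ is nef on $P$ for some $\varepsilon>0$. Since $\xi+3H$ is ample, so is $\xi$.
\end{proof}

\subsection{The largest components}
We need smooth complete intersections through a given subscheme. The following is a case of the Bertini theorem of Altman and Kleiman~\cite{AK79}.

\begin{lemm}\label{lemm:bertini}
Let $\Gamma\subset M$ be admissible, and assume that its ideal sheaf in $\P^r$ is generated by forms of degree $d_1$. Then a general $s\in S$ vanishing on $\Gamma$ belongs to $S^\circ$.
\end{lemm}

\begin{proof}
Away from $\Gamma$ this is Bertini's theorem. Let $x\in\Gamma$ be a point where the tangent space of $\Gamma$ has dimension $e$. The differentials on $M$ of the $c$ equations at $x$ range freely over a space of dimension $N-e$. They are dependent in codimension $N-e-c+1=n-e+1$. This is at least $1$ at every point of $\Gamma$, and at least $2$ outside a finite set.
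\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PN}]
The hypothesis for $j=1$ gives $d_c\geq N^{18}$. Put $k=\sum(2d_i+1)\leq3Nd_c$. Since $K_1=4N^7$ and $N\geq4$, condition~\eqref{eq:condition} holds.

Let $\NA_1$ and $\NA_2$ be the closures in $S^\circ$ of the loci where $X_s$ contains a line and a smooth conic respectively. They are contained in $\NA$, and are non-empty by Lemma~\ref{lemm:bertini}. They are irreducible, since the corresponding incidence varieties are vector bundles over the varieties of lines and of smooth conics. Fixing the line or the conic shows that both have codimension at most $k$.

By Theorem~\ref{thm:strong}, a very general member of $\NA_1$ or $\NA_2$ contains only finitely many lines and smooth conics. Lines depend on $2N-2$ parameters and conics on $3N-1$, so $\NA_1$ and $\NA_2$ have the stated codimensions. In particular $\NA_1\not\subset\NA_2$. The union of a line and a smooth conic depends on fewer than $5N$ parameters and imposes at least $3d_c$ conditions in degree $d_c$. Containing such a union thus has codimension at least $k+d_c-1-5N>k$. Hence $\NA_2\not\subset\NA_1$.

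Let now $\Sigma$ be any component of $\NA$ of codimension at most $k$. By Theorem~\ref{thm:strong}, its very general member contains a curve of degree
\[
e\leq K_1k/d_c\leq12N^8\leq d_c/(7N).
\]
Lemma~\ref{lemm:curves} forces $e\leq2$. So $\Sigma$ is $\NA_1$ or $\NA_2$. Since neither contains the other, both are components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:M}]
(1) It suffices to treat $K=K_1$. The minimum in the statement is greater than $1$. Suppose that a component $\Sigma$ of $\NA$ has smaller codimension, and put $k=\max(1,\codim\Sigma)$. Then~\eqref{eq:condition} holds and $K_1k/d_c<1$. Theorem~\ref{thm:strong} would produce a curve of degree less than $1$.

(2) In this proof, ``bounded'' and $O(1)$ refer to bounds depending only on $M\subset\P^r$. Fix a subscheme $\Gamma_0$ realizing $\ell=\ell_n(M)$. If $\Gamma_0\subset X$, then $\P(\Omega_{\Gamma_0})\subset\P(\Omega_X)$, so $\Omega_X$ is not ample. For $K$ large, Lemma~\ref{lemm:bertini} therefore gives
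\[
\codim\NA\leq k\coloneqq\sum h_{\Gamma_0}(d_i)=\ell\,\dd+O(1).
\]

Since $k/d_c$ is bounded, \eqref{eq:condition} holds for $K$ large. Let $X$ be a very general member of a component of $\NA$ of codimension at most $k$. By Theorem~\ref{thm:strong}, it contains a curve $Y$ of bounded degree on which $\Omega_X$ is not ample. Let $\nu\colon\tilde Y\to Y$ be the normalization. A vector bundle on a smooth complex curve is ample if all its nonzero quotient bundles have positive degree~\cite{Har71}. So there is a nonzero subbundle
\[
F\subset\nu^*T_X\subset\nu^*T_M\qquad\text{with }\deg F\geq0.
\]
Curves of bounded degree form a bounded family. By Grothendieck's boundedness lemma for saturated subsheaves of degree bounded below, so do the pairs $(Y,F)$.

Define $\Gamma\subset M$ by the ideal sheaf $\{f\in\mathcal I_Y\mid\mathrm df|_F=0\}$. By generic flatness and Noetherian induction, these subschemes also form a bounded family. We have $\Gamma\subset X$. Moreover $\nu^*\Omega_\Gamma$ maps onto $F^\vee$, so $\O_{\P(\Omega_\Gamma)}(1)$ is not ample.

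At a general point, the tangent space of $\Gamma$ is $F+T_Y$. If it had dimension $n$, then $\nu^*T_X$ would be the saturation of $F+T_{\tilde Y}$ in $\nu^*T_M$, and would have bounded degree. But this degree is $-K_M\cdot Y-\dd\deg Y$. For $K$ large, $\Gamma$ is therefore admissible, and $\deg\Gamma\geq\ell$.

In a bounded family, $h_\Gamma(d)=d\deg\Gamma+O(1)$, and the number of parameters is $O(1)$. Hence $\codim\NA\geq\ell\,\dd-O(1)$. Enlarging $K$ finishes the proof.
\end{proof}

\subsection{The condition on the degrees}\label{sse:condition}
Let $M=\P^N$, and let $j\geq1$ satisfy $2j+1<n$. Fix a linear subspace $\Lambda\cong\P^{2j+1}$. Take the first $c-j$ equations general among those vanishing on $\Lambda$, and the last $j$ general.

The first $c-j$ equations define a complete intersection that is smooth outside $\Lambda$. On $\Lambda$, their differentials range freely over the conormal space, of dimension $N-2j-1$, and so are dependent in codimension $n-j$. The singular locus thus has dimension at most $3j+1-n<j$, and the common zeros of the last $j$ equations avoid it. Hence $X$ is smooth.

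It contains the smooth variety $X\cap\Lambda$, of dimension $j+1$ and codimension $j$ in $\Lambda$. By Schneider's theorem~\cite{Sch92}, a smooth subvariety of a projective space whose dimension exceeds its codimension never has ample cotangent bundle. So $\Omega_X$ is not ample, and
\[
\codim\NA\leq c\binom{d_{c-j}+2j+1}{2j+1},
\]
whatever the $j$ largest degrees are. For these $j$, the exponent $2j+1$ cannot be increased in Theorem~\ref{thm:PN} or in Theorem~\ref{thm:M}.

\section{On Hilbert functions}\label{se:hilbert}

This section contains the elementary counts used above. The first two lemmas are classical; part~(1) of the first is \cite[Lemme~2.3]{Ben11}. The third is a variant of the count in \cite[Sect.~3]{BD18}.

\begin{lemm}\label{lemm:hilbert}
Let $B\subset\P^r$ be closed and let $t\geq1$.
\begin{enumerate}
\item If $\dim B\geq q\geq1$, then $h_B(t)\geq\binom{t+q}q\geq\big(\frac{t+1}q\big)^q$.
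\item If $B$ contains a curve of degree $e$, and $e'=\min(e,t+1)$, then
\[
h_B(t)\geq e'(t+1)-\tbinom{e'}2\geq e'(t+2)/2.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
The Hilbert function does not increase when one passes to a subvariety or to a linear projection. For~(1), project a $q$-dimensional subvariety onto $\P^q$. For~(2), project the curve birationally onto a plane curve of degree $e$, whose Hilbert function is $\sum_{i<e'}(t+1-i)$.
\end{proof}

\begin{lemm}[Macaulay]\label{lemm:macaulay}
Let $\bar Q$ be a graded quotient of $\bigoplus_iR(a_i)$, with all $a_i\geq0$. For $t\geq1$,
\[
\dim\bar Q_t\leq\dim\bar Q_1\cdot\max_i\frac{\dim R_{a_i+t}}{\dim R_{a_i+1}}.
\]
\end{lemm}

\begin{proof}
Passing to an initial submodule reduces us to the quotient of $R$ by a monomial ideal. Let $\mathcal M_p$ be the set of exponents of the monomials of degree $p$ outside the ideal. A divisor of such a monomial is again outside the ideal, so
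\[
(p+1)\,\#\mathcal M_{p+1}=\sum_{\alpha\in\mathcal M_{p+1}}\sum_l\alpha_l\leq\sum_{\beta\in\mathcal M_p}\sum_l(\beta_l+1)=(p+r+1)\,\#\mathcal M_p.
\]
This says that $\#\mathcal M_p/\dim R_p$ is non-increasing.
\end{proof}

\begin{lemm}\label{lemm:excess}
Fix $t,m\geq1$ and $1\leq j\leq c$. Consider the $s\in S$ for which there is a closed set $B\subset\P^r$, cut out by forms of degree $t$, with
\[
h_B(t)\leq m,\qquad\dim B\leq2j,\qquad\dim(B\cap X_s)>j.
\]
They lie in a closed subset of codimension at least $\min_{0\leq i<j}\binom{d_{c-i}+2i+2}{2i+2}-rm$.
\end{lemm}

\begin{proof}
First fix $B$. For $0\leq i\leq j$, let $B^i$ be the intersection of $B$ with the hypersurfaces of indices $c-j+1,\dots,c-i$, so that $B^j=B$. The inequality $\dim B^i\geq j+1+i$ holds for $i=0$ and fails for $i=j$. Choose $i<j$ such that it holds for $i$ and fails for $i+1$.

The hypersurface of index $c-i$ then contains a component of $B^{i+1}$ of dimension $j+1+i\geq2i+2$. The set $B^{i+1}$ does not depend on this hypersurface. By Lemma~\ref{lemm:hilbert}, this happens in codimension at least $\binom{d_{c-i}+2i+2}{2i+2}$.

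Next, each $B$ as in the statement contains $m$ points, not necessarily distinct, such that $B$ is the zero set of the forms of degree $t$ vanishing at these points. So the sets $B$ belong to a constructible family parametrized by a subset of $(\P^r)^m$. Letting $B$ vary lowers the codimension by at most $rm$.
\end{proof}

\begin{lemm}\label{lemm:curves}
Let $3\leq e\leq d_c/(7r)$. The $s\in S$ such that $X_s$ contains a curve of degree $e$ lie in a closed subset of codimension greater than $\sum(2d_i+1)$.
\end{lemm}

\begin{proof}
A curve of degree $e$ is cut out set-theoretically by cones of degree $e$. By B\'ezout's theorem, it is determined by any $e^2+1$ of its points. Such curves therefore depend on at most $(r-1)(e^2+1)$ parameters.

By Lemma~\ref{lemm:hilbert}, each of them imposes at least $2d_i+1$ conditions in degree $d_i$, and at least $ed_c-e^2/2$ in degree $d_c$. The codimension thus exceeds $\sum(2d_i+1)$ by at least
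\[
(e-2)d_c-1-e^2/2-(r-1)(e^2+1)\geq ed_c/3-2re^2>0.\qedhere
\]
\end{proof}

\end{document}
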